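\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\ZT}{\mathbb{Z}/2}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\MT}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}

\begin{document}
\title[A Hubbard--Masur theorem for 3-manifolds]{$\ZT$ harmonic 1-forms, measured laminations, and\\ a Hubbard--Masur theorem for 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
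We prove a three-dimensional version of the Hubbard--Masur theorem. On a closed, oriented, irreducible 3-manifold with an arbitrary Riemannian metric, the intersection numbers of an incompressible measured lamination are the heights of a unique $\ZT$ harmonic 1-form without null-homotopic closed transversals. Conversely, heights that are realized in this way for all metrics come from an incompressible measured lamination. We also show that the forms without null-homotopic closed transversals are exactly those that come from harmonic maps to $\mbR$--trees. No regularity of the zero locus is assumed. As an application, $\ZT$ harmonic 1-forms detect every incompressible surface up to isotopy.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $M$ is a closed, connected, oriented 3-manifold with universal cover $\tM$ and fundamental group $\Gamma$. Given a metric $g$, a $\ZT$ harmonic 1-form is a harmonic 1-form $\bv$ that is defined up to sign away from its zero locus $Z$. Taubes \cite{T1} found these forms as limits of divergent sequences of flat $\mathrm{SL}_2(\mathbb C)$ connections, and He, Wentworth and Zhang \cite{HWZ} related them to the Morgan--Shalen compactification. Using harmonic maps, they attached a $\ZT$ harmonic 1-form $\MH_g(\ell)$ to every nonzero length function $\ell$ of an action of $\Gamma$ on an $\mbR$--tree. We do not normalize its $L^2$ norm, so $\MH_g$ is homogeneous of degree one.

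On a Riemann surface, $\ZT$ harmonic 1-forms correspond to holomorphic quadratic differentials. Hubbard and Masur \cite{HM} proved that every measured foliation is realized by exactly one of them. In \cite[Sec.\ 7.5]{HWZ}, the map $\MH_g$ is proposed as the three-dimensional counterpart of this correspondence. However, $\MH_g$ need not be injective \cite[Sec.\ 6.4]{HWZ}, and the leaf space of $\MH_g(\ell)$ is only known to map to the given tree by a 1--Lipschitz map. Nor need $\MH_g$ be surjective, since Chen and He \cite{CH} constructed $\ZT$ harmonic 1-forms on $S^3$. This paper determines which forms come from trees, and which trees can always be recovered from their forms.

For a path $c$, put $\mu_\bv(c)=\int|\bv(\dot c)|$. The \emph{height} of $\gamma\in\Gamma$ is
$$
h_\bv(\gamma)=\inf\{\mu_\bv(c)\mid c\text{ is a loop freely homotopic to }\gamma\}.
$$
A \emph{transversal} is a $C^1$ path in $M\setminus Z$ that is nowhere tangent to $\ker\bv$. We call $\bv$ \emph{essential} if no closed transversal is null-homotopic in $M$.

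The intersection numbers $\ell_\lambda(\gamma)$ of a measured lamination $\lambda$ are defined in the same way from its transverse measure. Let $\ML(M)$ be the set of nonzero functions $\ell_\lambda$ with $\lambda$ incompressible (Definition \ref{def_inc}). Such laminations generalize weighted incompressible surfaces; see \cite{MS2,MS3,Oe,Ha}. Our main result is the following.

\begin{theorem}\label{thm_main}
Suppose $M$ is irreducible. For a nonzero function $\ell:\Gamma\to[0,\infty)$, the following are equivalent.
\begin{enumerate}
\item $\ell\in\ML(M)$.
\item For every Riemannian metric $g$ on $M$, there is an essential $\ZT$ harmonic 1-form with heights $\ell$.
\end{enumerate}
In this case, the form in (2) is unique and equals $\MH_g(\ell)$. It depends continuously on $\ell$, and its $L^2$ norm is strictly smaller than that of any other $\ZT$ harmonic 1-form with heights at least $\ell$. Its leaf space on $\tM$ is equivariantly isometric to the minimal subtree of the tree dual to the lamination.
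\end{theorem}

Thus every metric gives a continuous injection of $\ML(M)$ into the space of $\ZT$ harmonic 1-forms, inverted by taking heights, and no larger set of length functions has this property. The next result identifies the whole image of $\MH_g$. Here $d_\bv(x,y)$ is the infimum of $\mu_\bv$ over paths from $x$ to $y$ in $\tM$.

\begin{theorem}\label{thm_ess}
For a $\ZT$ harmonic 1-form $\bv$ on $(M,g)$, the following are equivalent.
\begin{enumerate}
\item $\bv$ is essential.
\item $\mu_\bv(a)=d_\bv(x,y)$ for every transversal $a$ from $x$ to $y$ in $\tM$.
\item $\bv=\MH_g(\ell)$ for some nonzero length function $\ell$.
\end{enumerate}
In this case $\bv=\MH_g(h_\bv)$. In particular, an essential form is determined by its heights.
\end{theorem}

The implication (3)$\Rightarrow$(2) is in \cite{HWZ}. Their Theorem 1.7 shows that (2) cannot hold on $S^3$ when all zeros of $\bv$ are cylindrical. Theorem \ref{thm_ess} removes this hypothesis, which matters because zero loci can be very irregular \cite{CH}.

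We give three applications. The first contrasts with the fact that the $\mathrm{SL}_2(\mathbb C)$ character variety may fail to detect incompressible surfaces \cite{BZ,Mo}.

\begin{corollary}\label{cor_surf}
Suppose $M$ is irreducible, and fix any metric. For every closed, connected, two-sided incompressible surface $S$, there is a unique essential form $\bv_S$ whose heights are the geometric intersection numbers with $S$. Almost every leaf of $\bv_S$ is a closed surface whose fundamental group maps onto a conjugate of $\pi_1(S)$. Non-isotopic surfaces give non-proportional forms.
\end{corollary}

\begin{corollary}\label{cor_taubes}
Suppose $M$ is irreducible, and let $[\ell]$ be a point of the Morgan--Shalen boundary. The leaf space of the corresponding Taubes limit is homothetic to the minimal tree of $\ell$, equivariantly and for every metric, if and only if $\ell\in\ML(M)$. For each metric, the map of \cite[Thm.\ 1.1]{HWZ} between the two compactifications is injective on the set of such points.
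\end{corollary}

\begin{corollary}\label{cor_haken}
Fix any metric on $M$. Then $M$ is Haken or reducible if and only if it carries an essential $\ZT$ harmonic 1-form.
\end{corollary}

W. Sun \cite[Conj.\ 1.5]{SunW} conjectures that every non-Haken hyperbolic 3-manifold has a metric with no $\ZT$ harmonic 1-forms at all. We do not prove this. Corollary \ref{cor_haken} shows only that every form on such a manifold has a null-homotopic closed transversal.

Our model is Wolf's proof of the Hubbard--Masur theorem by harmonic maps \cite{Wo}, but the step there that excludes folding is two-dimensional. We show instead that a typical fiber of the harmonic map stays within bounded distance of a leaf of the lamination. Coarse Alexander duality, in the spirit of Kapovich--Kleiner \cite{KK}, allows only two complementary components of the fiber to go far from this leaf. Recurrence of the flow dual to $\bv$ forces every component to do so, and hence the fiber is connected.

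For the converse, we stretch the metric across a Morgan--Shalen lamination. Stretching along surfaces was used in \cite{KM} to study the Thurston norm. The Dirichlet principle in Section \ref{sec_dir} adapts the length--area method behind the heights theorem of Marden and Strebel \cite{MaS}. Transitivity of harmonic forms goes back to Calabi \cite{Ca}, and was proved in the two-valued case by Chen, He and Yan \cite{CHY}.

\section{Length functions, $\ZT$ harmonic 1-forms, and $\mbR$--trees}

This section collects the results that we use from the literature.

\subsection{Length functions}
We refer to \cite{CM}. A \emph{$\Gamma$--tree} is an $\mbR$--tree $\MT$ with an isometric action of $\Gamma$. Its length function is
\begin{equation}\label{eq_len}
\ell_\MT(\gamma)=\inf_{q}d(q,\gamma q)=\max\{0,\ d(p,\gamma^2p)-d(p,\gamma p)\}\qquad\text{for any }p\in\MT .
\end{equation}
Length functions carry the topology of pointwise convergence. If $\ell_\MT\neq0$, the union of the axes is the unique minimal invariant subtree. Every direction in it contains a ray, and every segment in it is covered by finitely many segments of axes.

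A nonzero length function $\ell$ is \emph{abelian} if $\ell=|\xi|$ for a homomorphism $\xi:\Gamma\to\mbR$. In that case we take its minimal tree to be $\mbR$, with the action by translations. Otherwise the minimal tree is unique and has no fixed end.

A \emph{finite subtree} is the convex hull of finitely many points. A path-connected metric space that satisfies the four-point inequality is an $\mbR$--tree.

\subsection{$\ZT$ harmonic 1-forms}
We use \cite[Def.\ 3.1]{HWZ}. Thus $Z\subsetneq M$ is closed, and near each point of $M\setminus Z$ we have $\bv=\pm v$, where $v$ is a nowhere vanishing harmonic 1-form. Moreover $\bv$ and $\nabla\bv$ are square integrable, and $\bv$ satisfies a decay condition at $Z$. We also write $\bv$ for the lift to $\tM$, and $\tZ$ for its zero locus.

\begin{theorem}[{\cite{T2,Zh}, \cite[Thms.\ 3.3, 4.4, Props.\ 3.4, 3.5]{HWZ}}]\label{thm_forms}
The form $\bv$ extends continuously by zero across $Z$, and $Z$ has finite $1$--dimensional Hausdorff measure. The forms of unit $L^2$ norm are compact in the $C^0$ topology. The metric quotient $\MT_\bv$ of $(\tM,d_\bv)$ is an $\mbR$--tree.
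\end{theorem}

We call $\MT_\bv$ the \emph{leaf space}. Its length function is $h_\bv$.

\begin{definition}
A \emph{potential} of $\bv$ is a continuous equivariant map $u$ from $\tM$ to a $\Gamma$--tree $\MT$ which, near each point of $\tM\setminus\tZ$, is a primitive of $\bv$ followed by an isometric embedding of an interval.
\end{definition}

Local geodesics in a tree are geodesics. So a potential maps every transversal $a$ onto a geodesic of length $\mu_\bv(a)$, and
\begin{equation}\label{eq_trans}
\ell_\MT(\gamma)=\mu_\bv(c)>0\quad\text{for every closed transversal $c$ in the class of $\gamma$.}
\end{equation}
Every path can be $C^1$--approximated by paths that avoid $\tZ$. Hence
\begin{equation}\label{eq_lip}
d(u(x),u(y))\le d_\bv(x,y),\qquad \ell_\MT\le h_\bv .
\end{equation}

\subsection{Harmonic maps}
\begin{theorem}[{\cite{GS,KS1,KS2,SunX}, \cite[Sec.\ 5]{HWZ}}]\label{thm_harm}
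Let $\MT$ be a $\Gamma$--tree with $\ell_\MT\neq0$ that is a line or has no fixed end. There is an energy minimizing equivariant map $u$ from $\tM$ to the completion $\overline\MT$. It is a potential of a $\ZT$ harmonic 1-form $\bv$ with $|\bv|=|\nabla u|$, and it has the following properties.
\begin{enumerate}
\item The function $d(u,p)$ is subharmonic for every $p\in\overline\MT$.
\item For $r\le 1$ below the injectivity radius, $\sup_{B_{r/2}}|\bv|^2\le Cr^{-3}\int_{B_r}|\bv|^2$, where $C$ depends only on a curvature bound.
\item Every point has a neighborhood whose image lies in a finite subtree of $\overline{\MT}$.
\end{enumerate}
\end{theorem}

For an action on a line by translations, this is ordinary Hodge theory. By definition, $\MH_g(\ell)$ is the form obtained from the minimal tree of $\ell$.

\section{Closed transversals and the Dirichlet principle}\label{sec_dir}

In this section we prove Theorem \ref{thm_ess} and the basic properties of $\MH_g$.

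\subsection{The dual flow}
Let $N\to M\setminus Z$ be the double cover on which $\bv$ becomes a single-valued form $v$, and let $\sigma$ be its involution. The vector field $X$ dual to $v$ is divergence free, and $N$ has finite volume. A piecewise $C^1$ path in $N$ is \emph{positive} if $v$ is positive on its one-sided tangent vectors. After its corners are smoothed, a positive loop projects to a closed transversal.

\begin{lemma}\label{lem_flow}
Almost every trajectory of $X$ is defined for all time and is recurrent in both directions. Any two points of a component of $N$ are joined by a positive path. In particular, closed transversals exist.
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the flow, and let $\tau(z)$ be the forward lifetime of $z$. If $\tau(z)<\infty$, then $|v|\to0$ along the trajectory. On the other hand $|\frac{d}{ds}\log|v||\le|\nabla v|$ along trajectories. Since the flow preserves volume,
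$$
\int_N\int_0^{\min(\tau(z),s_0)}|\nabla v|(\Phi_sz)\,ds\,dz\le s_0\int_N|\nabla v|<\infty
$$
for every $s_0$. So $\tau=\infty$ almost everywhere, and likewise for negative times. Poincar\'e recurrence gives the first claim.

Choose a flow box $D^2\times(-\delta,\delta)$ around a given point, with $v=dt$ and $X$ vertical. Inside the box, a positive path joins $p$ to $q$ whenever $t(p)<t(q)$. A recurrent point in $\{t<-\delta/2\}$ gives a positive path from $\{t>\delta/2\}$ to $\{t<-\delta/2\}$. Thus any two points of $\{|t|<\delta/2\}$ are joined by positive paths in both directions, and the second claim follows by connectedness.
\end{proof}

\subsection{The Dirichlet principle}
\begin{proposition}\label{prop_dir}
Suppose $\bv$ has a potential whose target has length function $\ell$. Then $\bv=\MH_g(\ell)$. If $\bw\neq\bv$ is a $\ZT$ harmonic 1-form with $h_\bw\ge\ell$, then $\|\bw\|_{L^2}>\|\bv\|_{L^2}$.
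\end{proposition}

\begin{proof}
Suppose $h_\bw\ge\ell$. Let $z\in N$ be recurrent, with return times $s_k\to\infty$. In a flow box around $z$, the trajectory on $[0,s_k]$ can be closed up to a positive loop $c_k$ by changing a piece of bounded length. Let $\gamma_k$ be its class. By \eqref{eq_trans},
$$
\mu_\bv(c_k)=\ell(\gamma_k)\le h_\bw(\gamma_k)\le\mu_\bw(c_k).
$$
Therefore
$$
\int_0^{s_k}|\bv|^2(\Phi_sz)\,ds\le\int_0^{s_k}|\langle\bv,\bw\rangle|(\Phi_sz)\,ds+O(1).
$$
Divide by $s_k$, let $k\to\infty$, and integrate over $z$. Birkhoff's theorem gives $\|\bv\|^2_{L^2}\le\int_M|\langle\bv,\bw\rangle|$. Hence
$$
\int_M\min_\pm|\bw\pm\bv|^2\le\|\bw\|_{L^2}^2-\|\bv\|_{L^2}^2,
$$
which proves the last claim. We have $\ell\ne0$ by \eqref{eq_trans} and Lemma \ref{lem_flow}. By \eqref{eq_lip}, the last claim applies to the pair $\bv$, $\MH_g(\ell)$ in both orders, so these forms are equal.
\end{proof}

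\begin{proposition}\label{prop_cont}
The map $\MH_g$ is continuous for the $C^0$ topology.
\end{proposition}

\begin{proof}
Let $\ell_n\to\ell\ne0$. Let $u_n$ be a potential of $\bv_n=\MH_g(\ell_n)$ whose target has length function $\ell_n$, and put $r_n=\|\bv_n\|_{L^2}$. Along a subsequence, $\bv_n/r_n$ converges uniformly to a $\ZT$ harmonic 1-form $\bw$. By \eqref{eq_lip} we may also assume that the pseudo-metrics $d(u_n(x),u_n(y))/r_n$ converge locally uniformly to some $\rho$. The metric quotient of $(\tM,\rho)$ is a $\Gamma$--tree, and its length function is $\lim\ell_n/r_n$ by \eqref{eq_len}.

Near a point where $\bw\neq0$, the forms converge smoothly after a choice of signs. There $\rho(x,y)=|F(x)-F(y)|$ for a primitive $F$ of $\bw$, so the quotient map is a potential of $\bw$. By \eqref{eq_trans}, $\lim\ell_n/r_n$ is nonzero. Hence $r_n\to r\in(0,\infty)$, and $r\bw=\MH_g(\ell)$ by Proposition \ref{prop_dir}.
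\end{proof}

\subsection{Proof of Theorem \ref{thm_ess}}
Equation \eqref{eq_trans} gives (3)$\Rightarrow$(1). If (2) holds, then the projection $\tM\to\MT_\bv$ is a potential, so $\bv=\MH_g(h_\bv)$ by Proposition \ref{prop_dir}. It remains to prove (1)$\Rightarrow$(2). Assume that $\bv$ is essential.

\emph{Step 1: no path in a leaf of $\tM\setminus\tZ$ joins two distinct points of a transversal.} Otherwise, the subarc of the transversal followed by the leaf path is a loop in $\tM$. Project it to $M$ and lift it to a path in $N$ that starts at a point $z$ and is positive on the first part. By tilting the second part slightly, we obtain a positive path $m$ with the same endpoints. It projects to a null-homotopic loop in $M$, so by (1) it cannot end at $z$. Thus it ends at $\sigma z$.

By Lemma \ref{lem_flow}, there is a positive path $n$ from $\sigma z$ to $z$. Since $\sigma^*v=-v$, the reverse $n'$ of $\sigma\circ n$ is also a positive path from $\sigma z$ to $z$. The projections of $n$ and $n'$ are inverse loops. So the positive loop $m\,n\,m\,n'$ has null-homotopic projection, which contradicts (1).

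\emph{Step 2.} Let $a$ be a transversal from $x$ to $y$ in $\tM$, and let $c$ be another path from $x$ to $y$. We show that $\mu_\bv(a)\le\mu_\bv(c)$. We may assume that both are smooth and avoid $\tZ$. Let $f:D\to\tM$ be a smooth map of a half-disk whose two sides parametrize $a$ and $c$. Recall that $\tZ$ has locally finite length. By Eilenberg's inequality, applied to a submersive family of perturbations of $f$ relative to $\partial D$, we may assume that $P=f^{-1}(\tZ)$ is finite.

The form $\omega=f^*\bv$ is bounded, closed and two-valued on $D\setminus P$. On the associated double cover, the equation $\iota_Y(\mathrm{area})=\omega$ defines an area-preserving vector field $Y$. Its trajectories are mapped by $f$ into leaves of $\bv$, and the absolute flux of $Y$ across a curve is measured by $|\omega|$. Exactly one trajectory enters $D$ at each interior point of $a$.

These trajectories sweep out disjoint sets, whose total area is the $\mu_\bv$--integral of their lifetimes. Hence almost all of them have finite lifetime, and so either reach $\partial D$ or converge to a point of $P$. Those of the second kind have measure zero, because the flux across circles of radius $r$ about $P$ is $O(r)$.

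A trajectory cannot return to its starting point in $D$. If it did, it would be reversed by the covering involution, which would then fix its midpoint. By Step 1 it cannot reach any other point of $a$. So almost every trajectory ends on $c$, and distinct ones end at distinct points. By Sard's theorem, almost all of them meet $c$ transversely. Since holonomy preserves $|\omega|$, we obtain $\mu_\bv(a)\le\mu_\bv(c)$. \qed

\section{Incompressible measured laminations}

In this section and the next, $M$ is irreducible. Transverse measures have full support and no atoms, so there are no isolated leaves. A weighted closed surface is regarded as a band of parallel leaves.

\begin{definition}\label{def_inc}
A codimension-one measured lamination $(\lambda,\mu)$ is \emph{incompressible} if it is normal with respect to a triangulation of $M$, and every leaf of its lift $\tilde\lambda$ to $\tM$ is a plane that meets each tetrahedron in at most one normal disk.
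\end{definition}

Weighted two-sided incompressible surfaces are examples. So is every measured lamination that is essential in the sense of Gabai--Oertel \cite{GO}, after splitting along finitely many leaves if necessary. Indeed, by \cite{GO} it is carried by a branched surface such that the lifted leaves are planes meeting each lifted normal fiber at most once. One then takes a fine triangulation adapted to a fibered neighborhood of this branched surface.

Fix a nonempty incompressible $\lambda$. Each leaf of $\tilde\lambda$ is closed and separates $\tM$ into two sides. Since $\Gamma$ is infinite and $M$ is irreducible, $\tM$ is contractible.

\subsection{Leaves are uniformly embedded}
In a tetrahedron $\Delta$, the disks of $\tilde\lambda$ form at most five \emph{families} of parallel disks. Let $\epsilon>0$ be the least measure of a nonempty family. A component of $\Delta\setminus\tilde\lambda$ is a \emph{product piece} if it lies between two parallel disks, and a \emph{core piece} otherwise. Any two pieces in $\Delta$ are separated by a leaf, so a component of $\tM\setminus\tilde\lambda$ meets $\Delta$ in at most one piece. Any two core pieces in $\Delta$ are separated by a whole family.

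Part (1) of the next lemma is related to the existence of taut paths in \cite{Ha} and to the segment-closing property in \cite{GLP}. We give a direct proof.

\begin{lemma}\label{lem_unif}
For every $R$ there is $R'$ with the following properties, for every leaf $L$ of $\tilde\lambda$.
\begin{enumerate}
\item Two points of $L$ at distance at most $R$ in $\tM$ lie in a connected union of at most $R'$ normal disks of $L$.
\item A loop in a union of at most $R$ normal disks of $L$ is null-homotopic in a union of at most $R'$ normal disks of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite connected pattern of normal disks in a leaf persists in all nearby leaves. So (2) follows from the simple connectivity of the leaves and the compactness of $\lambda$.

For (1), call a sequence $\Delta_0,e_1,\Delta_1,\dots,e_k,\Delta_k$ a \emph{gallery} if each $e_i$ is a common edge of the tetrahedra $\Delta_{i-1}$ and $\Delta_i$. A leaf \emph{follows} the gallery if it meets every $e_i$. This is an open and closed condition on the disk of the leaf in $\Delta_0$.

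Suppose (1) fails. Then there are tetrahedra $\Delta,\Delta'$ and leaves $L_n$ that meet both, such that the shortest gallery from $\Delta$ to $\Delta'$ followed by $L_n$ has length tending to infinity. We may assume that the disks $L_n\cap\Delta$ lie in one family and converge strictly monotonically, say downwards, to a disk $D_\infty$.

Let $\mathcal L$ be the set of leaves through the disks above $D_\infty$, up to and including $L_1\cap\Delta$. After discarding finitely many $L_n$, we have $\mu(\mathcal L)<\epsilon$. A leaf of $\mathcal L$ that lies between two others separates them. Hence every leaf of $\mathcal L$ meets $\Delta'$, and the leaves of $\mathcal L$ that follow a given gallery form an interval. We obtain a contradiction by finding one gallery from $\Delta$ to $\Delta'$ that is followed by all sufficiently low leaves of $\mathcal L$.

Start with a gallery $G$ followed by $L_1$. If $G$ does not work, there is a lowest leaf $L_+\in\mathcal L$ that follows it. Just below $L_+\cap\Delta$ there is then a product piece, bounded below by a leaf $L_-\in\mathcal L$. Let $Q$ be the component of $\tM\setminus\tilde\lambda$ containing this piece. Some tetrahedron of $G$ contains a core piece of $Q$, since otherwise $L_-$ would follow $G$.

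\emph{Claim: $L_-$ follows a gallery from $\Delta$ to $\Delta'$, each of whose tetrahedra belongs to $G$ or contains a core piece of $Q$.}

The closure $\overline Q$ is bounded by a locally finite family of planes. It is therefore a retract of $\tM$, and so is simply connected. Write $\overline Q=P\cup C$, where $P$ and $C$ are the unions of the closed product pieces and the closed core pieces. The graph whose vertices are the components of $P$ and of $C$, and whose edges are the components of $P\cap C$, is a tree.

Each component of $P$ is an interval bundle whose two horizontal boundaries lie on two distinct leaves. Each component $W$ of $P\cap C$ is a union of fibers over a connected graph. So $W$ meets any leaf in a connected or empty set.

Choose piecewise linear paths $\beta_\pm\subset L_\pm$ from $\Delta$ to $\Delta'$, with $\beta_+$ inside the tetrahedra of $G$. Both start in the closed piece of $Q$ in $\Delta$ and end in the closed piece of $Q$ in $\Delta'$. An excursion that leaves a component through $W$ and comes back must return through $W$. It can be replaced by a path in $W\cap L_\pm\subset C$. We may therefore assume that both paths run through the same sequence $V_0,W_1,V_1,\dots,W_j,V_j$ of vertices and edges of the tree.

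Every $V_i\subset P$ in this sequence is bounded by $L_+$ and $L_-$. In such a $V_i$, project $\beta_+$ along the fibers to $L_-$. In each $V_i\subset C$, use $\beta_-$. Join the resulting paths inside the connected sets $W_i\cap L_-$. This gives a path in $L_-$ from $\Delta$ to $\Delta'$ that lies in $C$ and in the tetrahedra of $G$. The Claim follows.

Now repeat the construction with the new gallery and the leaves of $\mathcal L$ below $L_-$. The successive regions $Q$ are distinct, and they are separated from each other only by leaves of $\mathcal L$. As $\mu(\mathcal L)<\epsilon$, no tetrahedron contains core pieces of two of them. So the tetrahedron that obstructs each step was not added at an earlier step. It belongs to the original gallery, and it obstructs only once. The process therefore stops, and it produces the required gallery.
\end{proof}

\subsection{The dual tree}
For $x,y\in\tM$, let $d_\lambda(x,y)$ be the measure of the set of leaves that separate $x$ from $y$. This is a continuous pseudo-metric. It satisfies the four-point inequality because the leaves are disjoint. Its metric quotient is therefore a $\Gamma$--tree, the \emph{dual tree} $\MT_\lambda$. The projection $\pi:\tM\to\MT_\lambda$ maps each tetrahedron onto a finite subtree, which is the union of the images of its edges.

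\begin{lemma}\label{lem_fiber}
Every fiber of $\pi$ is a leaf or the closure of a component of $\tM\setminus\tilde\lambda$. In particular, all but countably many fibers are leaves. The length function of $\MT_\lambda$ is $\ell_\lambda$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_unif}(1), if $x_n$ and $y_n$ lie on a common leaf and converge to $x$ and $y$, then $x$ and $y$ lie on a common leaf. Suppose that other leaves accumulate on a leaf $L$ from one side, and let $y$ lie on that side. Choose a path from $L$ to $y$ that starts transversely and does not meet $L$ again. The leaves sufficiently close to $L$ on that side meet the path only near its starting point, and exactly once. So they separate $y$ from $L$, and $\pi(y)\ne\pi(L)$. Since no leaf is isolated, this proves the first claim.

Every segment of $\MT_\lambda$ is a finite union of images of subarcs of edges. Joining these subarcs inside the fibers gives a path from $x$ to $y$ of transverse measure $d_\lambda(x,y)$. No path has smaller measure, which proves the last claim.
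\end{proof}

The following theorem is used only for (2)$\Rightarrow$(1) in Theorem \ref{thm_main}.

\begin{theorem}[Morgan--Shalen \cite{MS2,MS3}]\label{thm_MS}
For every $\Gamma$--tree $\MT$ without a fixed point, there are an incompressible measured lamination $\lambda$ and an equivariant $1$--Lipschitz map $\MT_\lambda\to\MT$.
\end{theorem}

Morgan and Shalen obtain $\lambda$ from an equivariant transverse map $\tM\to\MT$, and arrange that it is fully carried by an incompressible branched surface. Such a measured lamination is essential in the sense of \cite{GO}, so Definition \ref{def_inc} applies to it.

\subsection{Coarse separation}
Let $L$ be a leaf of $\tilde\lambda$, and let $N_R(L)$ be its $R$--neighborhood. A set is \emph{deep} if it is not contained in any $N_R(L)$. The following is a form of coarse Alexander duality; compare \cite{KK}.

\begin{proposition}\label{prop_sep}
There are no three pairwise disjoint deep open subsets of $\tM$ whose boundaries lie in some $N_R(L)$.
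\end{proposition}

\begin{proof}
Let $V_\pm$ be the two sides of $L$, and let $U$ be open with $\partial U\subset N_R(L)$. It suffices to show that, outside some $N_{R'}(L)$, the set $U$ agrees with $\emptyset$, $V_+$, $V_-$ or $\tM$.

We use locally finite chains modulo $2$. Let $c$ be the sum of the tetrahedra contained in $U$. The cycle $\partial c$ is supported on a 2--complex $K$ within bounded distance of $L$. Map each vertex of $K$ to a nearest point of $L$. By Lemma \ref{lem_unif}, this extends over the edges and triangles to a map $r:K\to L$ that moves points a bounded distance.

Since $\tM$ is contractible and $\Gamma$ acts cocompactly, $r$ is homotopic to the inclusion through a homotopy with bounded tracks. In the plane $L$, the cycle $r_*\partial c$ is homologous to $k[L]=\partial(k[V_+])$ for some $k\in\{0,1\}$. So there is a 3--chain $b$, supported in some $N_{R'}(L)$, such that $c+b+k[V_+]$ is a cycle. The local degree of this cycle is constant on $\tM$. Far from $L$ it equals $1_U+k1_{V_+}$ modulo $2$, and the claim follows.
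\end{proof}

\section{Proof of the main theorem}

\subsection{Realizing a lamination}
\begin{theorem}\label{thm_real}
Let $\lambda$ be incompressible with $\ell_\lambda\neq0$, and let $\MT$ be the minimal subtree of $\MT_\lambda$. For every metric $g$, the form $\bv=\MH_g(\ell_\lambda)$ has a potential $u:\tM\to\MT$ such that
$$
d(u(x),u(y))=d_\bv(x,y)\qquad\text{for all }x,y\in\tM .
$$
For all $t\in\MT$ outside a set of length zero, $u^{-1}(t)$ is a single smooth leaf of $\bv$.
\end{theorem}

\begin{proof}
Suppose $f:\tM\to\MT_\lambda$ is equivariant and maps compact sets into finite subtrees. Then there is $R$ such that
\begin{equation}\label{eq_near}
f^{-1}(t)\subset N_R(\pi^{-1}(t))\qquad\text{for all }t\in\MT_\lambda .
\end{equation}
Indeed, take a compact set $K$ with $\Gamma K=\tM$. Since $\pi$ is onto, $f(K)\subset\pi(K')$ for some compact connected set $K'\supset K$. Any $R>\operatorname{diam}K'$ works, by equivariance. Note also that $\pi$ is bounded on every neighborhood $N_R(L)$ of a leaf.

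\emph{Step 1: $\MT$ is a line or has no fixed end.} Suppose $\Gamma$ fixes an end $e$, and $\MT$ has a branch point $p$. Choose $t_1,t_2\in\MT$ at distance $1$ from $p$, in two different directions that do not point to $e$. Choose $t\neq p$ on the ray from $p$ to $e$ such that $L=\pi^{-1}(t)$ is a leaf.

Let $F:\MT_\lambda\to\MT_\lambda$ move every point a distance $1+d(p,t)$ towards $e$. It is equivariant, and $F(t_i)=t$. By \eqref{eq_near} for $F\circ\pi$, both $\pi^{-1}(t_i)$ lie in some $N_R(L)$. Now take unbounded components of $\MT_\lambda\setminus\{t\}$, $\MT_\lambda\setminus\{t_1\}$ and $\MT_\lambda\setminus\{t_2\}$ that do not contain $p$. Their preimages are disjoint deep open sets with boundaries in $N_R(L)$. This contradicts Proposition \ref{prop_sep}.

Theorem \ref{thm_harm} now gives a harmonic map $u:\tM\to\overline\MT$. By Proposition \ref{prop_dir}, it is a potential of $\bv$.

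\emph{Step 2: $u$ maps compact sets into finite subtrees of $\MT$.} By Theorem \ref{thm_harm}(3), it suffices to show that $u(\tM)\subset\MT$. A point of $\overline\MT\setminus\MT$ is an endpoint of $\overline\MT$. If $u(x)$ were such a point, a neighborhood of $x$ would be mapped into a segment $[q,u(x)]$. The subharmonic function $d(u,q)$ would have a local maximum at $x$, so $u$ would be constant near $x$. This is impossible because $\tZ$ has no interior. Thus $u(\tM)\subset\MT$, and equality holds by minimality.

\emph{Step 3: typical fibers are connected.} Cover a compact part of $\tZ$ by small balls whose radii have bounded sum. As the balls shrink, $|\bv|$ tends to zero uniformly on them. By \eqref{eq_lip}, the set $u(\tZ)$ has length zero. Call $t\in\MT$ \emph{typical} if $t\notin u(\tZ)$ and $L=\pi^{-1}(t)$ is a leaf. By Lemma \ref{lem_fiber}, the other points form a set of length zero.

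For typical $t$, the set $\Sigma=u^{-1}(t)$ is a smooth, properly embedded surface tangent to $\ker\bv$. By Step 2 and \eqref{eq_near}, it lies in some $N_R(L)$.

Let $U$ be a component of $\tM\setminus\Sigma$. By Lemma \ref{lem_flow}, some point of $U$ lies on the lift of a recurrent trajectory. This trajectory is a transversal, and recurrence shows that both of its halves have infinite measure. So $u$ maps it onto a complete geodesic. One of the two halves avoids $\Sigma$ and stays in $U$, and $d(u,t)\to\infty$ along it. Since $d(u,\pi)$ is bounded, $U$ is deep.

By Proposition \ref{prop_sep}, $\tM\setminus\Sigma$ has at most two components. Every component of $\Sigma$ separates the simply connected manifold $\tM$. Hence $\Sigma$ is connected.

\emph{Step 4: $u$ realizes $d_\bv$.} Suppose two transversals have the same image $[p,q]$ under $u$. For each typical $t\in[p,q]$, their points over $t$ lie on one leaf. By continuity, their endpoints over $p$ are at $d_\bv$--distance zero, and so are their endpoints over $q$.

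Join $x,y\in\tM\setminus\tZ$ by a finite chain of transversals. After subdividing, each of them is mapped onto an edge of a finite simplicial tree. Whenever two consecutive ones traverse the same edge in opposite directions, delete both. By the previous paragraph, the remaining arcs still form a chain from $x$ to $y$, up to gaps of $d_\bv$--distance zero. When no deletion is possible, their images form a geodesic. Hence $d_\bv(x,y)\le d(u(x),u(y))$. Continuity and \eqref{eq_lip} complete the proof.
\end{proof}

\subsection{Heights that are realized for all metrics}
\begin{theorem}\label{thm_conv}
Let $\ell$ be a nonzero length function. If $\MH_g(\ell)$ has heights $\ell$ for every metric $g$, then $\ell\in\ML(M)$.
\end{theorem}

\begin{proof}
Let $\MT$ be the minimal tree of $\ell$. Theorem \ref{thm_MS} gives an incompressible $\lambda$ and an equivariant 1--Lipschitz map $\varphi:\MT_\lambda\to\MT$. We will find a new transverse measure on $\lambda$ with intersection numbers $\ell$. Constants $C$ below do not depend on $n$.

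\emph{Step 1: stretched metrics.} Let $n>1/\epsilon$. In each tetrahedron of $M$, cut every family into slabs of measure between $1/n$ and $2/n$, along finitely many of its disks including the two extreme ones. The slabs and the closed core pieces decompose $M$ into at most $Cn$ cells.

Along an edge, each cell occupies an interval of measure at most $2/n$, and each slab occupies one of measure at least $1/n$. So every cell meets a bounded number of others. Barycentric subdivision gives a triangulation of $M$ with at most $Cn$ simplices and with bounded vertex degrees. Give it the equilateral metric of edge length one.

We use the standard fact that such a space is uniformly bi-Lipschitz to a smooth Riemannian manifold with uniform bounds on curvature and injectivity radius. To see this, note that the dual handle decomposition has only finitely many types of handles, and give each type a fixed smooth metric compatible with the attachments. By the uniqueness of smooth structures in dimension three, we obtain a smooth metric $g_n$ on $M$ and a uniformly bi-Lipschitz homeomorphism onto $(M,g_n)$ that is homotopic to the identity. We use this homeomorphism to identify the two spaces. The lamination enters only topologically in what follows.

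Let $u_n:\tM\to\overline\MT$ be harmonic for $g_n$, with associated form $\bv_n=\MH_{g_n}(\ell)$. Define a comparison map by $\varphi\circ\pi$ on the vertices of the subdivision, and extend it equivariantly by geodesic coning. It is $C/n$--Lipschitz, and the volume of $g_n$ is at most $Cn$. Since $u_n$ minimizes energy,
$$
\|\bv_n\|^2_{L^2(M,g_n)}\le C/n .
$$

By Theorem \ref{thm_harm}(2), the oscillation of $u_n$ on a cell is at most $C$ times the $L^2$ norm of $\bv_n$ on a neighborhood of that cell of bounded size. For the cells in one original tetrahedron $\Delta$, these neighborhoods cover each point of $M$ a bounded number of times. Two points $x,y\in\Delta$ are joined by a chain of at most $C(n\,d_\lambda(x,y)+1)$ such cells. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_equi}
d(u_n(x),u_n(y))\le C\big(d_\lambda(x,y)+1/n\big)^{1/2}\qquad\text{for }x,y\in\Delta .
\end{equation}

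\emph{Step 2: uniform convergence.} Fix $x_0\in\tM$. By \eqref{eq_equi}, each $\gamma\in\Gamma$ moves $u_n(x_0)$ a bounded distance. So $u_n(x_0)$ stays within bounded distance of the axis or the fixed set of $\gamma$. If $\ell$ is not abelian, two of these sets are disjoint \cite{CM}, and hence $u_n(x_0)$ is bounded. If $\ell$ is abelian, we achieve this by adding constants to $u_n$.

Fix a non-principal ultrafilter. Let $\MT^*$ be the corresponding ultralimit of the constant sequence $\overline\MT$, with a fixed base point. It is a $\Gamma$--tree that contains $\overline\MT$ as a closed invariant subtree. By \eqref{eq_equi}, the ultralimit $u_*:\tM\to\MT^*$ of the maps $u_n$ is continuous.

Let $w$ be $u_*$ followed by the nearest point projection to $\overline\MT$. Put $b=d(u_*,w)$ and $b_n=d(u_n,w)$. These functions descend to $M$. By \eqref{eq_equi}, $b_n\to b$ uniformly along the ultrafilter.

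Suppose $m=\max b>0$, and let $\Omega=\{b>m/2\}\subset M$. The projection is locally constant off $\overline\MT$, so $w$ is locally constant over $\Omega$. Since $\Gamma$ has no fixed point, $\Omega\neq M$. Moreover $b_n$ is $g_n$--subharmonic on $\Omega$, so $\sup_\Omega b_n\le\sup_{\partial\Omega}b_n$. In the limit this gives $m\le m/2$, a contradiction.

Hence $u_n\to w$ uniformly along a subsequence. The fibers of $\pi$ are path connected by Lemma \ref{lem_fiber}. So \eqref{eq_equi} shows that $w=\psi\circ\pi$, where $\psi:\MT_\lambda\to\overline\MT$ is equivariant and continuous on every segment.

\emph{Step 3: a lower bound for heights.} Let $\gamma$ act on $\MT_\lambda$ with an axis $A$. Choose points $p_0,p_1,\dots,p_k=\gamma p_0$ in order along $A$. Lift a loop $c$ in the class of $\gamma$ to a path $\tilde c:\mbR\to\tM$ with $\tilde c(s+1)=\gamma\tilde c(s)$.

Let $s_i$ be the first time at which the projection of $\pi\circ\tilde c$ to $A$ reaches $p_i$. This projection is locally constant off $A$, so $\pi(\tilde c(s_i))=p_i$. Also $s_0<\dots<s_k=s_0+1$. By \eqref{eq_lip},
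$$
\mu_{\bv_n}(c)\ge\sum_{i=1}^kd(\psi(p_{i-1}),\psi(p_i))-2k\sup_M b_n .
$$
Take the infimum over $c$. By hypothesis $h_{\bv_n}(\gamma)=\ell(\gamma)$. Let $n\to\infty$, and then take the supremum over subdivisions. We obtain
$$
\ell(\gamma)\ge\operatorname{length}\big(\psi|_{[p_0,\gamma p_0]}\big)\ge d(\psi(p_0),\gamma\psi(p_0))\ge\ell(\gamma).
$$
So equality holds throughout. If instead $\gamma$ fixes a point of $\MT_\lambda$, then it fixes a point of $\overline\MT$, and $\ell(\gamma)=0$.

\emph{Step 4: the new measure.} Let $\MT'$ be the minimal subtree of $\MT_\lambda$. By Step 3, $\psi$ has finite length on every segment of $\MT'$. For a short transverse arc $\tau$, let $\nu(\tau)$ be the length of $\psi$ on $\pi(\tau)\cap\MT'$. This defines an invariant transverse measure without atoms. Its support is a sublamination $\lambda'$ of $\lambda$, which satisfies Definition \ref{def_inc} for the same triangulation.

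The $\nu$--measure of the leaves that separate $x$ from $\gamma x$ is the length of $\psi$ on $[\pi(x),\gamma\pi(x)]\cap\MT'$. By Step 3, its infimum over $x$ is $\ell(\gamma)$. Lemma \ref{lem_fiber} shows that $(\lambda',\nu)$ has intersection numbers $\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
Suppose $\ell\in\ML(M)$. The form $\MH_g(\ell)$ is essential by Theorem \ref{thm_ess}. By Theorem \ref{thm_real}, its leaf space is the minimal subtree of the dual tree, so its heights are $\ell$. It is unique by Theorem \ref{thm_ess}. The statements about its norm and about continuity are Propositions \ref{prop_dir} and \ref{prop_cont}.

Conversely, suppose (2) holds. Then $\ell$ is the length function of a leaf space. By Theorem \ref{thm_ess}, the form in (2) is $\MH_g(\ell)$ for every $g$. Theorem \ref{thm_conv} gives $\ell\in\ML(M)$. \qed

\section{Applications}

\subsection{Incompressible surfaces}
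\begin{proof}[Proof of Corollary \ref{cor_surf}]
The simplicial tree $\MT_S$ dual to $S$ has no fixed point \cite[Prop.\ 1.5.2]{Sh}. It is minimal because $\Gamma$ is transitive on its edges. Theorem \ref{thm_main} gives $\bv_S$, with leaf space $\MT_S$.

Let $u$ be the potential of Theorem \ref{thm_real}, and let $t$ be a typical interior point of an edge. The orbit $\Gamma t$ is closed and discrete, so $u^{-1}(t)$ projects to a closed surface in $M$. Since $u^{-1}(t)$ is connected, the fundamental group of this surface maps onto the stabilizer of $t$, which is conjugate to $\pi_1(S)$.

Thus the line spanned by $\bv_S$ determines the conjugacy class of $\pi_1(S)$. By Waldhausen's theorem \cite{Wa}, this class determines $S$ up to isotopy.
\end{proof}

\subsection{The Taubes boundary}
\begin{proof}[Proof of Corollary \ref{cor_taubes}]
By \cite[Thm.\ 1.1]{HWZ}, the Taubes limit corresponding to $[\ell]$ is the normalization of $\bv=\MH_g(\ell)$. If $\ell\in\ML(M)$, its leaf space is homothetic to the minimal tree by Theorem \ref{thm_main}. In particular, the Taubes limit determines $[\ell]$ among such points.

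Conversely, suppose the two trees are equivariantly homothetic for every $g$. Then $h_\bv$ is a multiple of $\ell$. By \eqref{eq_trans} and \eqref{eq_lip}, the two functions have the same positive value on the class of a closed transversal. So $h_\bv=\ell$, and Theorem \ref{thm_conv} applies.
\end{proof}

\subsection{Haken manifolds}
\begin{proof}[Proof of Corollary \ref{cor_haken}]
If $M$ is Haken or reducible, then $\Gamma$ acts on a tree with nonzero length function $\ell$, and $\MH_g(\ell)$ is essential. Conversely, if $\bv$ is essential, then $h_\bv\neq0$ by Theorem \ref{thm_ess} and \eqref{eq_trans}. So $\Gamma$ acts on an $\mbR$--tree without a fixed point. If $M$ is irreducible, it is therefore Haken by the theorem of Morgan and Shalen \cite{MS3}.
\end{proof}

\end{document}
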